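\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Breakdown of temperature fronts with vertical viscosity]{Finite-time breakdown of temperature fronts for the unforced 2D Boussinesq system with vertical viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sharp temperature fronts for the 2D Boussinesq system in a periodic channel, with vertical viscosity, no heat diffusion and no external force. Smooth graph fronts are locally well posed, but they cannot overturn without a singularity. At infinite Prandtl number we prove that \emph{every} non-flat front with the hot fluid below blows up before an explicit time, and that the vorticity grows at least like $(T^*-t)^{-1}$. Each such front also breaks down at all sufficiently large finite Prandtl numbers, in the sense that the vorticity or the curvature becomes unbounded. At an arbitrary Prandtl number, breakdown from rest occurs for an $L^1$-open and dense set of fronts. The passage to finite Prandtl number rests on a compactness argument for graph fronts that needs only energy bounds.
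\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\mathbb{Z}$ and $\Omega=\T\times(-1,1)$. We study the Boussinesq system with vertical viscosity
\begin{equation}\label{B}
\begin{cases}
\partial_t\theta+u\cdot\nabla\theta=0,\\
\ep(\partial_tu+u\cdot\nabla u)-\partial_2^2u+\nabla p=\theta e_2,\\
\divg u=0,\\
u_2=\partial_2u_1=0\ \text{ on }\partial\Omega,\qquad \int_\Omega u_1\dd x=0.
\end{cases}
\end{equation}
The unknowns are the temperature $\theta$, the velocity $u$ and the pressure $p$, and $\ep\ge0$ is the inverse Prandtl number. For $\ep>0$, rescaling time and velocity turns \eqref{B} into the usual system with dissipation $\nu\partial_2^2u$, where $\nu=\ep^{-1/2}$. The case $\ep=0$ is the infinite Prandtl number model. We write $\omega=\partial_1u_2-\partial_2u_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

A central question about the 2D Boussinesq system is how much dissipation is needed to rule out singularities. Full viscosity is enough, by Chae \cite{Cha} and Hou and Li \cite{HL}. So is horizontal viscosity \cite{DP,LLT}, and so is vertical viscosity together with vertical heat diffusion \cite{CW,LT}. Vertical viscosity alone is recorded as an open case by Li and Titi \cite{LT}. Without viscosity, Chen and Hou \cite{CH} obtained blowup at a boundary. See also \cite{ABC,Z} for recent constructions for the porous media equation, and \cite{ABC} for an announcement concerning the forced inviscid Boussinesq system.

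The same question can be asked about a \emph{temperature front}, a curve across which $\theta$ jumps:
\begin{equation}\label{Q}
\text{does a smooth front stay smooth, with a Lipschitz velocity, for all time?}
\end{equation}
With full viscosity the answer is yes. Danchin and Zhang \cite{DZ} propagated $C^{1,\gamma}$ regularity, Gancedo and Garc\'ia-Ju\'arez \cite{GG} controlled the curvature and the $C^{2,\gamma}$ norm, and Chae, Miao and Xue \cite{CMX} reached every class $C^{k,\gamma}$. We show that with vertical viscosity the answer is no.

We consider fronts which cross the channel:
\begin{equation}\label{front}
\theta(x,t)=\sigma\,1_{\{x_2<h(x_1,t)\}},\qquad \sigma=\pm1 .
\end{equation}
For $\sigma=1$ the hot fluid lies below, which is the Rayleigh--Taylor unstable case. Data are called \emph{admissible} if $h_0\in C^\infty(\T)$, $\|h_0\|_{L^\infty}<1$, and $u_0\in C^\infty(\overline\Omega)$ is divergence free, tangent to $\partial\Omega$ and of mean zero. No initial velocity is prescribed when $\ep=0$. The mean $\bar h$ of $h$ is conserved. The curvature of the front is $\kappa=h_{xx}(1+h_x^2)^{-3/2}$, where we write $x$ for $x_1$ in functions of one variable.

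The first theorem identifies what happens at the end of the lifespan. Regular solutions are defined in Definition \ref{def}.

\begin{theorem}\label{T1}
Let $\ep\geq 0$ and $\sigma=\pm1$. Admissible data generate a unique maximal regular solution of \eqref{B}, \eqref{front} on an interval $[0,T^*)$. It satisfies $h\in C([0,T^*);C^\infty(\T))$, and $\nabla u$ is bounded on $\Omega\times[0,T]$ for every $T<T^*$. Suppose that $T^*<\infty$.
\begin{enumerate}[(1)]
\item If $\ep=0$, then $\|\omega(t)\|_{L^\infty}\ge c/(T^*-t)$ for some $c>0$ and all $t$ close to $T^*$.
\item If $\ep>0$, then $\displaystyle\limsup_{t\to T^*}\big(\|\omega(t)\|_{L^\infty}+\|\kappa(t)\|_{L^\infty}\big)=\infty$.
\end{enumerate}
\end{theorem}

Neither $\omega$ nor $\kappa$ depends on how the front is parametrized. Hence $T^*<\infty$ is a singularity of the flow, and the solution does not continue smoothly as a front that is no longer a graph. Our main result is that this singularity occurs.

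\begin{theorem}\label{T2}
Let $\sigma=1$, let the data be admissible with $h_0$ non-constant, and put
\[
T_0=\frac{64}{3(1-\bar h^2)^2}\,\log\frac{2\pi}{\|h_0-\bar h\|_{L^2(\T)}^2}.
\]
Write $T^*_\ep$ for the lifespan.
\begin{enumerate}[(1)]
\item At infinite Prandtl number, $T^*_0\le T_0$.
\item One has $\limsup_{\ep\to0}T^*_\ep\le T_0$. In particular $T_\ep^*<\infty$ for all sufficiently small $\ep>0$.
\end{enumerate}
\end{theorem}

No symmetry or size condition is imposed, and the front may be analytic. For Prandtl numbers that are not large we have the following.

\begin{theorem}\label{T3}
Let $\ep>0$ be arbitrary.
\begin{enumerate}[(1)]
\item Let $\sigma=1$ and $\tau>0$. There is an open dense subset $\mathcal U$ of $L^1(\T;[-1,1])$ such that $T^*\le\tau$ for every admissible $h_0\in\mathcal U$, provided that $u_0$ is zero or sufficiently small in $L^2$.
\item Let $\sigma=\pm1$, let $h_0$ be admissible and non-constant, and put $S=(\sin\frac{\pi x_2}{2},0)$. If $\lambda$ is large enough, then $T^*<\infty$ for every admissible $u_0$ with $\|u_0-\lambda S\|_{L^2}\le1$.
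\end{enumerate}
\end{theorem}

\begin{remark}
The sign condition in Theorem \ref{T2}(1) is needed. Stable fronts of small amplitude are globally regular by Proposition \ref{stable}.
\end{remark}

\begin{remark}
Three questions remain open here. Our temperatures are discontinuous, so we do not settle the problem of \cite{LT} for smooth $\theta_0$. For $\ep>0$ we do not decide which of the two quantities in Theorem \ref{T1}(2) blows up. Finally, the threshold on $\ep$ in Theorem \ref{T2}(2) depends on the data.
\end{remark}

We now describe the proofs. The vorticity solves
\begin{equation}\label{V}
\ep(\partial_t\omega+u\cdot\nabla\omega)-\partial_2^2\omega=\sigma h_x\,\delta(x_2-h),\qquad\omega|_{\partial\Omega}=0 .
\end{equation}
While the front is transversal to the vertical direction, the viscosity absorbs this singular source. Estimates on tangential derivatives, in the spirit of Chemin's striated regularity \cite{Che} and of \cite{CMX}, then give local well-posedness. Near a vertical tangent the source is too strong. For $\ep>0$ we detect this by testing \eqref{V} on boxes of width $L^3$, height $L$ and duration $L^2$, which is the scaling of Kolmogorov's hypoelliptic equation.

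It remains to show that the front cannot stay a graph. We use the potential energy, as Kiselev and Yao \cite{KY} and Kiselev, Park and Yao \cite{KPY} did to prove growth in infinite time; see \cite{GGS} for the energy balance of Stokes interfaces. In those settings fine oscillations can make the dissipation small. For graph fronts with $\ep=0$ they cannot, because the dissipation controls the variance of $h$ at every horizontal frequency. The variance therefore grows exponentially, while the walls keep it bounded. Turning followed by breakdown is known for certain Muskat interfaces \cite{CCFGL,CCFG}, by a different mechanism.

As $\ep\to0$ we have no uniform higher-order estimates near the singular time. Instead we show that graph fronts cannot create oscillations in the limit. This uses renormalization \cite{DL} and a defect argument of the kind introduced by Lions and Masmoudi \cite{LM}. Monotonicity in $x_2$ replaces the missing derivative $\partial_1u_2$. The resulting inequality loses a logarithm, which is removed as in Yudovich's uniqueness proof \cite{Y}.

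Section \ref{S2} states the tangential estimates and proves some auxiliary lemmas. Section \ref{S3} treats $\ep=0$ and Section \ref{S4} treats $\ep>0$. The tangential estimates are proved in Section \ref{S5}, and the local solution is constructed in the appendix.

\section{Preliminaries and auxiliary lemmas}\label{S2}

A norm without subscript is the $L^2$ norm in space. Constants may depend on $\ep$, except in Subsection \ref{large}.

\subsection{Tangential Sobolev spaces and related estimates}

We straighten the front by the change of variables
\[
x_1=x,\qquad x_2=\frac{y+h(x,t)}{1+y\,h(x,t)},\qquad (x,y)\in\T\times(-1,1),
\]
and keep the same names for functions in the new variables. The front becomes $\{y=0\}$. With $a=(1+hy)^2/(1-h^2)$ and $b=(1-y^2)/(1-h^2)$, we have
\[
\partial_2=a\partial_y,\qquad \partial_1=\partial_x-bh_x\partial_y .
\]
Let $U=u|_{y=0}$. In vorticity form, the system \eqref{B}, \eqref{front} reads
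\begin{align}
&h_t+U_1h_x=U_2,\label{H}\\
&\ep(\omega_t+u_1\omega_x)+\beta\omega_y-(a^2\omega_y)_y=\sigma g\,\delta(y),\qquad \omega|_{y=\pm1}=0.\label{W}
\end{align}
Here $u=\nabla^\perp\Delta_D^{-1}\omega$, with $\Delta_D$ the Dirichlet Laplacian in the original variables, and
\[
g=\frac{h_x}{1-h^2},\qquad \beta=aa_y+\ep\big(au_2-bU_2-b(u_1-U_1)h_x\big).
\]

Write $|f|_m=\|f\|_{H^m(\T)}$, $X^m=L^2_yH^m_x$ and $Z^m=L^\infty_yH^m_x$. One-dimensional Sobolev inequalities give
\begin{equation}\label{emb}
\|f\|_{Z^m}\le C(\|f\|_{X^m}+\|f_y\|_{X^m}),\qquad \sup_x\|f(x,\cdot)\|_{L^2_y}^2\le C\|f\|_{X^0}\|f\|_{X^1},
\end{equation}
and, for $m\ge2$ and $j\le m$,
\begin{equation}\label{com}
\|[\partial_x^j,f]w\|\le C\|f\|_{Z^m}\|w\|_{X^{m-1}} .
\end{equation}
We set
\[
E_m=|h|_{m+1}^2+\ep\|\omega\|_{X^m}^2,\qquad D_m=\|\omega_y\|_{X^m}^2,\qquad D_{-1}=0,\qquad d(h)=1-\|h\|_{L^\infty}.
\]

\begin{definition}\label{def}
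A regular solution on $[0,T]$ is a weak solution $(h,\omega)$ of \eqref{H}--\eqref{W} such that $\inf_t d(h)>0$ and, for all $m$,
\[
h\in L^\infty_T(H^m),\qquad \omega\in L^\infty_T(X^m),\qquad \omega_y\in L^2_T(X^m).
\]
\end{definition}

The next two lemmas are proved in Section \ref{S5}. In both, the functions have the regularity of Definition \ref{def}.

\begin{lemma}\label{Lu}
Let $u=\nabla^\perp\Delta_D^{-1}\omega$, where $\omega$ vanishes on the walls.
\begin{enumerate}[(1)]
\item If $m\ge2$ and $|h|_m+d(h)^{-1}\le K$, then
\begin{align}
&\|u\|_{Z^{m-1}}\le C_K\|\omega\|_{X^{m-1}},\qquad \|u\|_{Z^m}\le C_K\sqrt{D_{m-1}},\label{u1}\\
&\|u\|_{Z^m}\le C_K\big(\|\omega\|_{X^m}+|h|_{m+1}\|\omega\|_{X^{m-1}}\big),\label{u2}\\
&\|u\|_{Z^{m+1}}\le C_K\big(\sqrt{D_m}+|h|_{m+1}\sqrt{D_{m-1}}\big).\label{u3}
\end{align}
\item If $\|h_x\|_{L^\infty}$, $d(h)^{-1}$, $\|\partial_2u\|_{L^\infty}$ and $\sup_{x_1}\|\partial_2^2u(x_1,\cdot)\|_{L^2}$ are at most $K$, then
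\begin{equation}\label{u4}
\|u\|_{Z^2}\le C_K\big(1+|h|_2+\sqrt{D_1}\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{lemma}\label{Llin}
Regard \eqref{H} and \eqref{W} as linear equations with given coefficients. For $m\ge1$,
\begin{equation}\label{eh}
\frac{\dd}{\dd t}|h|_{m+1}\le C\|\partial_xU_1\|_{L^\infty}|h|_{m+1}+C(1+\|h_x\|_{L^\infty})|U|_{m+1}.
\end{equation}
For $\ep>0$ and $m\ge2$, with constants depending on $\inf a$,
\begin{equation}\label{ew}
\begin{split}
\ep\frac{\dd}{\dd t}\|\omega\|_{X^m}^2+cD_m\le C\Big(&\|a^2\|_{Z^m}^2D_{m-1}+|g|_m^2+\big(\|u_1\|_{Z^m}+\|\beta\|_{L^\infty}^2\big)\|\omega\|_{X^m}^2\\
&+\|\beta\|_{Z^m}\sqrt{D_{m-1}}\,\|\omega\|_{X^m}\Big).
\end{split}
\end{equation}
For $m=0,1$, \eqref{ew} holds with each $\|f\|_{Z^m}$ replaced by $\|f\|_{L^\infty}+\|f_x\|_{L^\infty}$.
\end{lemma}

These estimates lead to the following statement, which is proved in the appendix.

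\begin{proposition}\label{loc}
Admissible data generate a unique maximal regular solution. If its lifespan $T^*$ is finite, then
\begin{equation}\label{cont}
\sup_{t<T^*}\big(E_1+d(h)^{-1}\big)+\int_0^{T^*}D_1\dd t=\infty .
\end{equation}
\end{proposition}

\subsection{Some auxiliary lemmas}

Extend $u_1,p$ evenly and $u_2,\omega,\theta$ oddly across the walls. The momentum equation then holds on the torus $\T\times(\R/4\mathbb Z)$. With $f=\theta e_2-\ep\omega u^\perp$, computing the Leray projection of $f$ gives
\begin{equation}\label{Ler}
\ep\partial_tu-\partial_2^2u=f_2e_2-\partial_2\mathcal Kf,\qquad \mathcal Kf=\Delta^{-1}(\curl f,\divg f),\qquad\|\mathcal Kf\|_{C^{1/2}}\le C\|f\|_{L^4}.
\end{equation}

\begin{lemma}\label{L0}
Let $\ep=0$. Then
\begin{equation}\label{expl}
\omega(x_1,x_2)=\tfrac\sigma2\,h_x\,\big(1+\min\{x_2,h\}\big)\big(1-\max\{x_2,h\}\big),
\end{equation}
and
\begin{equation}\label{b0}
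\|\partial_2u\|_{L^\infty}\le C\|h-\bar h\|_{L^\infty}^{1/4},\qquad \sup_{x_1}\|\partial_2^2u(x_1,\cdot)\|_{L^2}\le C(\|h_x\|_{L^\infty}).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{expl} is the solution of \eqref{V} on each vertical line.

Subtracting a function of $x_2$ from $\theta$ does not change $u$, so in \eqref{Ler} we may take $f=(\theta-\sigma1_{\{x_2<\bar h\}})e_2$. The oscillation of $\partial_2u-\mathcal Kf$ on a vertical line is then at most $2|h-\bar h|$. Since $\partial_2u$ has mean zero on that line, the first bound follows.

Next, $\partial_2^2u=\nabla p-\theta e_2$ and $\|\nabla p\|_{L^8}\le C$. Also $\Delta p=\partial_2\theta$, so $p$ is harmonic off the front. By the mean value property, $|\nabla p|\le Cr^{-1/4}$, where $r$ is the distance to the union of the front and the walls. We have $r\ge c\min\{|x_2-h(x_1)|,1-|x_2|\}$ with $c=c(\|h_x\|_{L^\infty})$, which gives the second bound.
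\end{proof}

\begin{lemma}\label{Lip}
Let $\ep>0$. A regular solution on $[0,T]$ with admissible data has bounded vorticity. If $|\omega|\le M$ on $\Omega\times[0,T]$, then $|\nabla u|\le C(M,T,u_0)$ there, and this constant is nondecreasing in $T$.
\end{lemma}

\begin{proof}
By \eqref{emb} and \eqref{u1}, $u\cdot\nabla\omega\in L^2_T(L^\infty_{x_1}L^2_{x_2})$. For $s\leq T/\ep$, the one-dimensional heat semigroup $e^{s\partial_2^2}$ maps $L^2$ to $L^\infty$ with norm $O(s^{-1/4})$, and measures to $L^\infty$ with norm $O(s^{-1/2})$. Duhamel's formula for \eqref{V} on each vertical line shows that $\omega$ is bounded.

If $|\omega|\le M$, then $u$ and $f$ are bounded in terms of $M$, and
\[
\|\partial_2e^{s\partial_2^2}f_2\|_{L^\infty}\le Cs^{-1/2},\qquad \|\partial_2^2e^{s\partial_2^2}\mathcal Kf\|_{L^\infty}\le Cs^{-3/4}.
\]
Thus \eqref{Ler} bounds $\partial_2u$. The remaining derivatives are $\partial_1u_1=-\partial_2u_2$ and $\partial_1u_2=\omega+\partial_2u_1$.
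\end{proof}

We record three consequences of the equations. Since $u_2=0$ on the walls,
\begin{equation}\label{wall}
d(h(t))\ge d(h_0)\exp\Big(-\int_0^t\|\partial_2u_2\|_{L^\infty}\dd s\Big).
\end{equation}
Differentiating \eqref{H} shows that the slope $q=h_x$, followed along a particle of the front, satisfies
\begin{equation}\label{slope}
\dot q=\omega+(1-q^2)\partial_2u_1+2q\,\partial_2u_2 .
\end{equation}
Finally let $N(t)=\|h(t)-\bar h\|_{L^2(\T)}^2\le2\pi$. We have $\int\theta u_2=\frac{\dd}{\dd t}\int\theta x_2=\frac\sigma2N'$, so the energy identity is
\begin{equation}\label{en}
\ep\|u(t)\|^2+2\int_0^t\|\partial_2u\|^2\dd s=\ep\|u_0\|^2+\sigma\big(N(t)-N(0)\big).
\end{equation}

The next lemma requires no regularity of the front.

\begin{lemma}\label{coer}
Let $h:\T\to[-1,1]$ be measurable and let $\theta$ be given by \eqref{front}. Assume that
\begin{equation}\label{weak}
\int_\Omega\partial_2u\cdot\partial_2\varphi\dd x=\int_\Omega\theta\varphi_2\dd x
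\end{equation}
for all smooth divergence-free $\varphi$ tangent to $\partial\Omega$. Then
\[
2\|\partial_2u\|^2\ge c_*N,\qquad c_*=\tfrac3{64}(1-\bar h^2)^2 .
\]
\end{lemma}

\begin{proof}
Let $H$ be the mean-zero primitive of $h-\bar h$, so that $\|H\|_{L^2(\T)}^2\le N$. Put $\zeta(x_2)=1-x_2^2$ and $\varphi=\nabla^\perp(H\zeta)$. Smoothing $H$ shows that this field may be used in \eqref{weak}. We have
\[
\|\partial_2\varphi\|^2=8\|H\|_{L^2(\T)}^2+\tfrac83N\le\tfrac{32}3N .
\]
Since $\zeta$ is concave and nonnegative,
\[
\sigma\int_\Omega\theta\varphi_2\dd x=\int_\T(h-\bar h)\int_{\bar h}^h\zeta\dd x_2\dd x_1\ge\tfrac12\zeta(\bar h)N .
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Breakdown of fronts at infinite Prandtl number}\label{S3}

In this section $\ep=0$. By Lemma \ref{L0}, $\partial_2u$ is bounded by an absolute constant and $|\nabla u|\le C(1+\|h_x\|_{L^\infty})$. By \eqref{wall}, the front stays away from the walls on bounded time intervals.

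\subsection{Blowup of the vorticity: proof of Theorem \ref{T1}(1)}\label{S31}

Suppose that $T^*<\infty$ and that $h_x$ is bounded on $[0,T^*)$. In the variables $(x,y)$, formula \eqref{expl} writes $\omega$ as $h_x$ times a continuous function of $(y,h)$ that is smooth on each side of $y=0$. Hence $\sqrt{D_1}\le C(1+|h|_2)$. By \eqref{b0} we may apply \eqref{u4}, which gives $|U|_2\le C(1+|h|_2)$. Moreover $\partial_xU=(\partial_1+h_x\partial_2)u$ is bounded. Now \eqref{eh} with $m=1$ and Gronwall's inequality bound $|h|_2$. This contradicts \eqref{cont}, so the slope is unbounded.

On the front, $\omega=\frac\sigma2(1-h^2)q$. Thus \eqref{slope} gives $|\frac{\dd}{\dd t}\arctan q|\le C$. The function $\arctan\|h_x(t)\|_{L^\infty}$ is therefore Lipschitz, and it tends to $\pi/2$ at $T^*$. For $t$ near $T^*$ we obtain
\[
\|\omega(t)\|_{L^\infty}\ge\tfrac12d(h)\|h_x(t)\|_{L^\infty}\ge\tfrac12d(h)\cot\big(C(T^*-t)\big)\ge\frac c{T^*-t}.
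\]

\subsection{Unstable fronts: proof of Theorem \ref{T2}(1)}

By \eqref{en} and Lemma \ref{coer}, $N'\ge c_*N$. Hence $N(0)e^{c_*t}\le N(t)\le2\pi$ for all $t<T^*$. This is the bound $T^*\le T_0$.

\subsection{Global regularity of small stable fronts}

\begin{proposition}\label{stable}
Let $\ep=0$, $\sigma=-1$, $Q>0$ and $|\bar h|<1$. There is $\delta=\delta(Q,\bar h)>0$ with the following property. If $h_0$ is admissible with mean $\bar h$, $\|h_0'\|_{L^\infty}<Q$ and $N(0)\le\delta$, then $T^*=\infty$ and $N(t)\le N(0)e^{-c_*t}$.
\end{proposition}

\begin{proof}
The decay follows from \eqref{en} and Lemma \ref{coer}. As long as $\|h_x\|_{L^\infty}\le Q$, we have $\|h-\bar h\|_{L^\infty}^3\le CQN\le CQ\delta$. Then \eqref{b0} and \eqref{slope} give
\[
\dot q=-\tfrac12(1-\bar h^2)q+O_Q(\delta^{1/12}).
\]
For small $\delta$, $|q|$ cannot reach $Q$. By Subsection \ref{S31}, $T^*=\infty$.
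\end{proof}

\section{Breakdown of fronts at finite Prandtl number}\label{S4}

\subsection{Control of the slope: proof of Theorem \ref{T1}(2)}

Let $\ep>0$. Suppose that $T^*<\infty$ and that $\omega$ and $\kappa$ are bounded on $[0,T^*)$. By Lemma \ref{Lip} and \eqref{wall}, $\nabla u$ and $d(h)^{-1}$ are bounded too. The constants below depend on these bounds.

We claim that $h_x$ is bounded. If not, then for arbitrarily small $L>0$ there are a time $t_0\in[T^*/2,T^*)$ and a point of the front at which $|h_x|\ge L^{-3/2}$. Let $P(t)$ be the particle through this point, and let $\vartheta=\arctan h_x$. By \eqref{slope}, $\vartheta$ is Lipschitz in time along $P$. Hence
\[
\tfrac\pi2-|\vartheta(P_1(t),t)|\le CL^{3/2}\qquad\text{for }t\in I=[t_0-L^2,t_0].
\]
Since $\partial_x\sin\vartheta=\kappa$, it follows that $1-|\sin\vartheta|\le CL^3$ when $t\in I$ and $|x-P_1(t)|\le L^3$. On this set,
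\begin{equation}\label{steep}
h_x\text{ has a fixed sign, and }|h_x|\ge cL^{-3/2}.
\end{equation}

Take $0\le\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac12,\frac12]$, and a nonzero $0\le\rho\in C_c^\infty(0,1)$. Put
\[
\phi(x,t)=\chi\Big(\frac{x_1-P_1(t)}{L^3}\Big)\chi\Big(\frac{x_2-P_2(t)}{L}\Big)\rho\Big(\frac{t_0-t}{L^2}\Big).
\]
For small $L$ this function is supported away from the walls, and \eqref{V} gives
\begin{equation}\label{test}
\sigma\iint\phi(x_1,h,t)\,h_x\dd x_1\dd t=-\iint\omega\,\big(\ep(\partial_t+u\cdot\nabla)\phi+\partial_2^2\phi\big)\dd x\dd t .
\end{equation}
On the support of $\phi$ we have $|u-\dot P|\le CL$, so the bracket is $O(L^{-2})$. The support has measure $O(L^6)$. Thus the right side of \eqref{test} is $O(L^4)$.

By \eqref{steep}, $h$ is monotone on $[P_1,P_1+L^3/2]$ and changes there by at least $cL^{3/2}/2$. Both spatial cutoffs equal $1$ until it has changed by this amount. The integrand on the left of \eqref{test} has one sign, so that side has modulus at least $cL^{3/2}L^2$. We arrive at $L^{7/2}\le CL^4$, which is false for small $L$. This proves the claim.

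It follows that $h$ is bounded in $W^{2,\infty}$. Therefore $a^2,u_1,\beta,g$ and their first $x$-derivatives are bounded. Using \eqref{ew} with $m=0$ and then with $m=1$, we bound $E_1$ and $\int_0^{T^*}D_1\dd t$. This contradicts \eqref{cont}, and the proof of Theorem \ref{T1} is complete.

\subsection{Large Prandtl numbers: proof of Theorem \ref{T2}(2)}\label{large}

Suppose that $\ep_n\to0$ and that the corresponding regular solutions $(\theta^n,u^n,p^n)$ all exist on $[0,T]$. We must show that $T\le T_0$.

\medskip
\emph{Step 1. Weak limits.} By \eqref{en}, $\sqrt{\ep_n}\,u^n$ is bounded in $L^\infty_T(L^2)$ and $\partial_2u^n$ is bounded in $L^2_T(L^2)$. The component $u_2^n$ vanishes on the walls, and $u_1^n$ has mean zero on each vertical line. So $\|u^n\|\le C\|\partial_2u^n\|$. By incompressibility, $u_1^n$ is bounded in $L^2_T(H^1)$.

Along a subsequence, $u^n\rightharpoonup u$ and $\partial_2u^n\rightharpoonup\partial_2u$ in $L^2_T(L^2)$. By the transport equation we may also assume that $\theta^n(t)\rightharpoonup\theta(t)$ in $L^2$, uniformly in $t$. The limit takes values in $[0,1]$ and is nonincreasing in $x_2$. The convergence of $\theta^n$ is strong in $C([0,T];(H^1)')$, so $u_1^n\theta^n\rightharpoonup u_1\theta$.

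Put $w^n=u_2^n-u_2$, and let $F$ be a weak $L^2$ limit of $(\theta^n-\theta)w^n$. Then $u^n_2\theta^n\rightharpoonup u_2\theta+F$, and
\begin{equation}\label{lim}
\partial_t\theta+\divg(u\theta)+\partial_2F=0
\end{equation}
with no flux through the walls. Since $\theta^n$ takes only the values $0$ and $1$,
\[
(\theta^n-\theta)^2\rightharpoonup\eta:=\theta(1-\theta).
\]
Our aim is to prove that $\eta=0$.

\medskip
\emph{Step 2. The pressure.} On the doubled torus,
\[
p^n=\Delta^{-1}\partial_2\theta^n-\ep_n\Delta^{-1}\partial_i\partial_j(u_i^nu_j^n).
\]
The first term converges strongly in $L^2_T(L^2)$. To treat the second, let $v=u^n(t)$. For $j=1,2$,
\begin{equation}\label{lad}
\|v_1v_j\|\le\|v_1\|_{L^\infty_{x_1}L^2_{x_2}}\|v_j\|_{L^2_{x_1}L^\infty_{x_2}}\le C\|v\|\|\partial_2v\| .
\end{equation}
For nonzero vertical frequencies $l$ we have $\sum_kl^4(k^2+l^2)^{-2}\le C|l|$. The Plancherel and Minkowski inequalities then give
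\[
\|\Delta^{-1}\partial_2^2(v_2^2)\|\le C\int\|v_2^2\|_{H^{1/2}_{x_2}}\dd x_1\le C\int\|v_2\|_{L^\infty_{x_2}}\|v_2\|_{H^{1/2}_{x_2}}\dd x_1\le C\|v\|\|\partial_2v\| .
\]
So the second term of $p^n$ is $O(\sqrt{\ep_n})$ in $L^2_T(L^2)$, and $p^n\to p$ strongly in that space. The inertial terms tend to zero in distributions. Hence $-\partial_2^2u+\nabla p=\theta e_2$, and \eqref{weak} holds for almost every $t$.

\medskip
\emph{Step 3. A bound on the defect.} Let $\phi=\phi(x_1,t)$ be smooth and compactly supported in $\T\times(0,T)$. Multiplying the equation for $u_2^n$ by $\phi u_2^n$ gives
\[
\iint\phi|\partial_2u_2^n|^2=\iint\phi\,(\theta^nu_2^n+p^n\partial_2u_2^n)+\frac{\ep_n}2\iint(u_2^n)^2(\partial_t\phi+u_1^n\partial_1\phi).
\]
The last term is $O(\sqrt{\ep_n})$ by \eqref{lad}. The limit equation gives the same identity for $(\theta,u,p)$, without that term. Subtracting, we find that
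\[
\int_{-1}^1|\partial_2w^n|^2\dd x_2\ \longrightarrow\ e(x_1,t):=\int_{-1}^1F\dd x_2
\]
in distributions. In particular $e\ge0$.

Since $|w^n|^2\le\int_{-1}^1|\partial_2w^n|^2\dd x_2$, Young's inequality yields $2|F|\le\lambda\eta+e/\lambda$ almost everywhere, for every rational $\lambda>0$. We optimize in $\lambda$ and then integrate in $x_2$ to get
\begin{equation}\label{def1}
|F|\le\sqrt{\eta\,e},\qquad \sqrt e\le\int_{-1}^1\sqrt\eta\dd x_2 .
\end{equation}

\medskip
\emph{Step 4. The defect vanishes.} For this step extend $\theta,u_1$ evenly and $u_2,F$ oddly across the walls, so that \eqref{lim} holds on the doubled torus. A subscript $\delta$ denotes convolution in space with a nonnegative product mollifier supported in the ball of radius $\delta$, whose factors are even and nonincreasing on $[0,\infty)$. Then $\theta_\delta$ is still nonincreasing in $x_2$ on $(-1,1)$, because a point of $(-1,1)$ is closer to any other such point than to its mirror image. We have
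\[
\partial_t\theta_\delta+u\cdot\nabla\theta_\delta+\partial_2F_\delta=r_1+r_2,\qquad r_j=u_j\partial_j\theta_\delta-(u_j\partial_j\theta)_\delta ,
\]
where $u_j\partial_j\theta$ means $\partial_j(u_j\theta)-\theta\partial_ju_j$, with no summation.

Since $u_1\in L^2_T(H^1)$ and $\theta$ is bounded, the commutator lemma \cite[Lemma II.1]{DL} shows that $r_1\to0$ in $L^1$. On each vertical line, $\partial_2\theta$ is a measure of mass at most $2$. Thus
\[
\|r_2(t)\|_{L^1}\le2\sup_{|z|\le\delta}\int_\T\sup_{x_2}|u_2(x+z,t)-u_2(x,t)|\dd x_1 .
\]
This tends to zero in $L^1(0,T)$, because $u_2$ is square integrable in $(x_1,t)$ with values in the continuous functions of $x_2$.

For $0<\mu<\frac12$ let $\Phi(s)=\sqrt{s(1-s)+\mu}$. Then $|\Phi''|\le C\Phi^{-3}$, and so
\[
\int_0^1|\Phi''(s)|\sqrt{s(1-s)}\dd s\le C_1\log\frac1\mu
\]
with an absolute constant $C_1$. By \eqref{def1} and the Cauchy--Schwarz and Jensen inequalities, $|F_\delta|\le\sqrt{\theta_\delta(1-\theta_\delta)}\sqrt{e_\delta}$, where $e_\delta$ does not depend on $x_2$. By monotonicity we may use $s=\theta_\delta$ as the variable on each vertical line. This gives
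\begin{align*}
\frac{\dd}{\dd t}\int_\Omega\Phi(\theta_\delta)&=\int_\Omega\Phi''(\theta_\delta)\,\partial_2\theta_\delta\,F_\delta+\int_\Omega\Phi'(\theta_\delta)(r_1+r_2)\\
&\le C_1\log\frac1\mu\int_\T\sqrt{e_\delta}\dd x_1+C_\mu\|r_1+r_2\|_{L^1}.
\end{align*}
Let $\delta\to0$ and put $B(t)=\int_\Omega\Phi(\theta(t))$. By \eqref{def1}, $\int_\T\sqrt e\dd x_1\le B$. Gronwall's inequality yields
\[
B(t)\le\mu^{-C_1(t-t_0)}B(t_0),\qquad 0\le t_0\le t\le T .
\]
If $\eta(t_0)=0$, then $B(t_0)=4\pi\sqrt\mu$. Letting $\mu\to0$ shows that $\eta(t)=0$ for $0\leq t-t_0\le1/(4C_1)$. Since $\eta(0)=0$, finitely many such steps give $\eta=0$ on $[0,T]$.

\medskip
\emph{Step 5. Conclusion.} We now have $\theta(t)=1_{\{x_2<h(x_1,t)\}}$ for a measurable function $h$, and $\theta^n(t)\to\theta(t)$ strongly. Hence the fronts converge in $L^2(\T)$ for each $t$. Passing to the limit in \eqref{en} and using Lemma \ref{coer}, we get
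\[
N(t)\ge N(0)+2\int_0^t\|\partial_2u\|^2\dd s\ge N(0)+c_*\int_0^tN\dd s .
\]
Therefore $N(0)e^{c_*T}\le2\pi$, that is, $T\le T_0$.

\subsection{Arbitrary Prandtl numbers: proof of Theorem \ref{T3}}

Both parts use the fact that $\sigma\theta$ is nonincreasing in $x_2$ for $t<T^*$.

\medskip
\emph{Proof of (1).} Non-constant step functions with values in $(-1,1)$ are dense in $L^1(\T;[-1,1])$. Let $h_*$ be one of them. It suffices to show that $T^*\le\tau$ whenever $\|h_0-h_*\|_{L^1}+\|u_0\|$ is small enough. Suppose instead that there are solutions $(\theta^n,u^n)$ with lifespan greater than $\tau$ for which this quantity is at most $n^{-3}$.

Put $\theta_*=1_{\{x_2<h_*\}}$ and $A=\ep^{-1}\nabla^\perp\Delta_D^{-1}\partial_1\theta_*$, so that $\ep A$ is the Leray projection of $\theta_*e_2$. The energy estimate gives $\|u^n(t)\|\le n^{-3}+Ct$. Fix $s\in[0,1]$. The transport equation shows that $\theta^n(s/n)\rightharpoonup\theta_*$, and the convergence is strong in $L^2$ because all these functions are indicators. Testing the momentum equation with smooth fields that satisfy the boundary conditions shows that $n\,u^n(s/n)\rightharpoonup sA$ in $L^2$.

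After a translation, $h_*$ jumps down from $z_+$ to $z_-$ at $x_1=0$. Let $\Sigma=\{0\}\times(z_-,z_+)$, and let $\psi\ge0$ be smooth and supported in a small disk centered on $\Sigma$. In that disk $\theta_*=1_{\{x_1<0\}}$, so $\int\theta^n(0)\partial_2\psi=O(n^{-3})$. By monotonicity and the transport equation,
\[
0\le n^2\int\theta^n(1/n)\,\partial_2\psi\ \longrightarrow\ \frac12\int\theta_*\,A\cdot\nabla\partial_2\psi=\frac12\int_\Sigma A_1\,\partial_2\psi\dd x_2 .
\]
Thus $A_1$ is nonincreasing along $\Sigma$.

On the other hand, near $\overline\Sigma$ the distribution $\partial_1\theta_*$ is minus the length measure on $\Sigma$. Integrating the Newtonian kernel gives
\[
\ep A_1(0,x_2)=\frac1{2\pi}\log\frac{x_2-z_-}{z_+-x_2}+O(1)\qquad\text{on }\Sigma .
\]
This tends to $-\infty$ at $z_-$ and to $+\infty$ at $z_+$, a contradiction.

\medskip
\emph{Proof of (2).} Choose points $\xi,\xi'\in\T$ and heights $z,z'$ with $h_0(\xi)<z<z'<h_0(\xi')$. Choose $s_0>0$ such that
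\[
\xi+s_0\sin\tfrac{\pi z}2=\xi'+s_0\sin\tfrac{\pi z'}2\pmod{2\pi}.
\]
Let $\Theta(x,s)=\sigma\theta_0(x_1-s\sin\frac{\pi x_2}2,x_2)$. Then $\Theta(\cdot,s_0)$ equals $1$ near a point at height $z'$, and $0$ near the point directly below it at height $z$. So it is not nonincreasing in $x_2$.

Suppose that $T^*>s_0/\lambda$ for a sequence of data as in the statement with $\lambda\to\infty$. The field $V=\lambda e^{-\pi^2t/(4\ep)}S$ solves the momentum equation with $\theta=0$. Hence
\[
\frac{\dd}{\dd t}\|u-V\|\le\frac{\pi\lambda}2\|u-V\|+C,
\]
and $\|u-V\|$ is bounded on $[0,s_0/\lambda]$, uniformly in $\lambda$. It follows that $\lambda^{-1}u(s/\lambda)\to S$ in $L^\infty(0,s_0;L^2)$. By uniqueness for transport by the smooth field $S$, we get $\sigma\theta(s_0/\lambda)\rightharpoonup\Theta(s_0)$. Weak limits preserve monotonicity, so this is impossible.

\section{Tangential estimates: proof of Lemmas \ref{Lu} and \ref{Llin}}\label{S5}

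\subsection{Proof of Lemma \ref{Lu}}

If one component of $w\in H^1(\Omega;\R^2)$ vanishes on the walls, then $\|\nabla w\|^2=\|\divg w\|^2+\|\curl w\|^2$. In the straightened variables,
\[
(\divg w,\curl w)=w_x+\mathsf Aw_y,\qquad \mathsf A=\begin{pmatrix}-bh_x&a\\-a&-bh_x\end{pmatrix}.
\]
We use this for two divergence-free fields. The first is $w=u$, with curl $f=\omega$. The second is $w=v:=\partial_2u$, with curl $f=a\omega_y$. Expanding in Fourier series on the doubled torus shows that $v\in H^1$ and that $v_1=0$ on the walls. In both cases the other component has mean zero, so Poincar\'e's inequality applies.

Put $W_j=\|w\|_{X^{j+1}}+\|w_y\|_{X^j}$. Applying the identity to $\partial_x^iw$, which is justified by difference quotients in $x$, gives
\begin{equation}\label{dc}
W_j\le C\Big(\|f\|_{X^j}+\sum_{1\le i\le j}\|[\partial_x^i,\mathsf A]w_y\|\Big),
\end{equation}
where $C$ depends on $\|h_x\|_{L^\infty}$ and $d(h)$. In particular $W_0\le C\|f\|$, and
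\begin{equation}\label{dc1}
W_1\le C\Big(\|f\|_{X^1}+(1+|h|_2)\sup_x\|w_y(x,\cdot)\|_{L^2_y}\Big).
\end{equation}

(1) By \eqref{emb}, the supremum in \eqref{dc1} is at most $C\sqrt{W_0W_1}$. Hence $W_1\le C_K\|f\|_{X^1}$. For $2\le j\le m$ we have $\|\mathsf A\|_{Z^j}\le C_K(1+|h|_{j+1})$. Then \eqref{com}, \eqref{dc} and induction on $j$ give
\[
W_{m-1}\le C_K\|f\|_{X^{m-1}},\qquad W_m\le C_K\big(\|f\|_{X^m}+|h|_{m+1}\|f\|_{X^{m-1}}\big).
\]
With $w=u$, these bounds and \eqref{emb} yield \eqref{u2} and the first part of \eqref{u1}. With $w=v$ we have $\|f\|_{X^j}\le C_K\sqrt{D_j}$ for $j\le m$. Moreover $u_y=v/a$, so
\[
\|u_y\|_{X^m}\le C_K\|v\|_{X^m},\qquad \|u_y\|_{X^{m+1}}\le C_K\big(\|v\|_{X^{m+1}}+|h|_{m+1}\|v\|_{X^m}\big).
\]
Since $\|\omega\|_{X^j}\le C\sqrt{D_j}$, \eqref{emb} now gives \eqref{u3} and the second part of \eqref{u1}.

(2) Here the supremum in \eqref{dc1} is at most $C_K$, for both $w=u$ and $w=v$. Hence
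\[
\|u\|_{X^2}+\|v\|_{X^2}\le C_K\big(1+|h|_2+\sqrt{D_1}\big).
\]
Also $\|u_y\|_{X^2}\le C_K(\|v\|_{X^2}+|h|_2\|v\|_{L^\infty})$, and \eqref{u4} follows from \eqref{emb}. \qed

\subsection{Proof of Lemma \ref{Llin}}

Estimate \eqref{eh} is the energy estimate for \eqref{H}, combined with the Moser inequality
\[
\|[\partial_x^j,U_1]h_x\|\le C\big(\|\partial_xU_1\|_{L^\infty}|h|_j+|U_1|_j\|h_x\|_{L^\infty}\big).
\]
For \eqref{ew}, apply $\partial_x^j$ to \eqref{W} for $j\le m$, pair with $\partial_x^j\omega$, and sum. The diffusion contributes at least $(\inf a)^2D_m$. By \eqref{emb} and \eqref{com}, its commutator, the source, the term $u_1\omega_x$ and the term $\beta\omega_y$ are bounded, respectively, by constant multiples of
\begin{gather*}
\|a^2\|_{Z^m}\sqrt{D_{m-1}D_m},\qquad |g|_m\sqrt{D_m},\qquad \|u_1\|_{Z^m}\|\omega\|_{X^m}^2,\\
\big(\|\beta\|_{L^\infty}\sqrt{D_m}+\|\beta\|_{Z^m}\sqrt{D_{m-1}}\big)\|\omega\|_{X^m}.
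\end{gather*}
Young's inequality gives \eqref{ew}. When $m\le1$, at most one derivative falls on a coefficient, and we estimate it in $L^\infty$. \qed

\section{Appendix: proof of Proposition \ref{loc}}

We allow any smooth $h_0$ with $d(h_0)>0$ and any $\omega_0\in\bigcap_mX^m$, so that the construction can be restarted at a later time.

\medskip
\emph{Step 1. Higher norms.} Let $m\ge2$ and suppose that $E_{m-1}+d(h)^{-1}\le K$. For $\ep>0$, Lemma \ref{Lu} and the product rule give
\[
\|a^2\|_{Z^m}+\|\beta\|_{L^\infty}\le C_K,\qquad |g|_m+\|\beta\|_{Z^m}\le C_K\big(1+\sqrt{E_m}\big).
\]
We insert these bounds, together with \eqref{u1} and \eqref{u3}, into Lemma \ref{Llin}. The result is
\begin{equation}\label{tame}
\frac{\dd}{\dd t}E_m+cD_m\le C_K\Big(D_{m-1}+\big(1+\sqrt{D_{m-1}}\big)(1+E_m)\Big).
\end{equation}
For $\ep=0$, formula \eqref{expl} gives $D_m\le C_K(1+E_m)$, and \eqref{tame} follows from \eqref{eh} and Lemma \ref{Lu}.

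\medskip
\emph{Step 2. Iteration.} Let $\ep>0$ and start from $(h^0,\omega^0)=(h_0,0)$. Given $(h^n,\omega^n)$, compute the coefficients $u^n,U^n,a^n,\beta^n,g^n$. Let $(h^{n+1},\omega^{n+1})$ solve the linear equations \eqref{H}--\eqref{W} with these coefficients and the given data. The first equation is solved by characteristics. The second is solved by the Galerkin method, with a Fourier basis in $x$ and a sine basis in $y$.

Assume that on $[0,T]$, with $T\leq 1$,
\begin{equation}\label{ind}
|h^n|_3\le|h_0|_3+1,\qquad d(h^n)\ge\tfrac12d(h_0),\qquad \sup_t\|\omega^n\|_{X^2}^2+\int_0^TD_2^n\dd t\le R .
\end{equation}
By Lemma \ref{Lu}, the norms of $u^n,\beta^n$ in $L^\infty_T(Z^2)$ and of $u^n$ in $L^2_T(Z^3)$ are at most $C_R$. The bounds on $a^n$ and $g^n$ do not involve $R$. For $j=0,1,2$, \eqref{ew} therefore gives
\[
\ep\frac{\dd}{\dd t}\|\omega^{n+1}\|_{X^j}^2+cD_j^{n+1}\le C_0D_{j-1}^{n+1}+C_R\big(1+\|\omega^{n+1}\|_{X^j}^2\big),
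\]
with $c$ and $C_0$ independent of $R$. A weighted sum of these three inequalities bounds the last quantity in \eqref{ind}, at step $n+1$, by $C_0'(1+\|\omega_0\|_{X^2}^2)e^{C_RT}$. By \eqref{H} and \eqref{eh},
\[
|h^{n+1}|_3\le|h_0|_3+C_R\sqrt T,\qquad \|h^{n+1}-h_0\|_{L^\infty}\le C_RT.
\]
Take $R=2C_0'(1+\|\omega_0\|_{X^2}^2)$ and then $T$ small. Then \eqref{ind} holds for all $n$. The time $T$ depends only on $E_2(0)$ and $d(h_0)$.

Higher norms are bounded on the same interval, by induction on $m\ge3$. Put $S^n(t)=\sup_{[0,t]}E_m^n+c\int_0^tD_m^n$. Repeat the computation of Step 1 for the iterates. The factors $(D^n_{m-1})^{1/2}$ are bounded in $L^2(0,T)$ by the induction hypothesis, so
\[
S^{n+1}(t)\le C+\tfrac12S^n(t)+C\Big(\int_0^t(S^n+S^{n+1})^2\dd s\Big)^{1/2}.
\]
Gronwall's inequality, applied to $\max_{k\le n}S^k$, gives a bound independent of $n$.

\medskip
\emph{Step 3. Convergence and uniqueness.} Let $\delta$ denote the difference of the iterates $n$ and $n-1$. The difference $\delta w$ solves the div-curl system of Section \ref{S5} with the extra source $-\delta\mathsf A\,w_y$, whose norm is at most $C|\delta h|_1\|w_y\|_{X^1}$. The change in the mean-zero condition is $O(|\delta h|_1\|w\|)$. Taking $w=u$ and $w=v$, we get
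\[
\|\delta u\|_{Z^0}\le C\big(\|\delta\omega\|+|\delta h|_1\big),\qquad \|\delta u\|_{Z^1}\le C\Big(\|\delta\omega_y\|+\big(1+\sqrt{D_1^n}\big)|\delta h|_1\Big).
\]
Put $\mathsf h_n=\|\delta h\|_{L^\infty_T(H^1)}$ and $\mathsf w_n=\|\delta\omega\|_{L^\infty_T(L^2)}+\|\delta\omega_y\|_{L^2_T(L^2)}$. Estimate the difference of \eqref{H} in $H^1$ and that of \eqref{W} in $L^2$, using \eqref{ind} and $\|fw\|\le C\|f\|_{Z^0}\|w\|_{X^1}$. This gives
\[
\mathsf h_{n+1}\le C\sqrt T(\mathsf h_n+\mathsf w_n),\qquad \mathsf w_{n+1}\le C\mathsf h_n+C\sqrt T\,\mathsf w_n .
\]
For small $T$, the quantity $4C\mathsf h_n+\mathsf w_n$ decays geometrically. By interpolation, the iterates converge to a regular solution. The equations show that $h$ and $\omega$ are continuous in time with values in every $H^m$ and $X^m$, respectively. The same difference estimates prove uniqueness.

For $\ep=0$ we iterate only in $h$ and define $\omega^n$ by \eqref{expl}. Then $\mathsf w_n\le C\mathsf h_n$, and the argument is unchanged.

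\medskip
\emph{Step 4. Continuation.} Suppose that $T^*<\infty$ and that \eqref{cont} fails. Then \eqref{tame} with $m=2$ bounds $E_2$ on $[0,T^*)$. Restarting Steps 2 and 3 at a time close to $T^*$ extends the solution beyond $T^*$, a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing. arXiv:2609.16470.

\bibitem{CW} C. Cao and J. Wu, Global regularity for the two-dimensional anisotropic Boussinesq equations with vertical dissipation. Arch. Ration. Mech. Anal., \textbf{208} (2013), 985--1004.

\bibitem{CCFG} A. Castro, D. C\'ordoba, C. Fefferman and F. Gancedo, Breakdown of smoothness for the Muskat problem. Arch. Ration. Mech. Anal., \textbf{208} (2013), 805--909.

\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez, Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves. Ann. of Math., \textbf{175} (2012), 909--948.

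\bibitem{Cha} D. Chae, Global regularity for the 2D Boussinesq equations with partial viscosity terms. Adv. Math., \textbf{203} (2006), 497--513.

\bibitem{CMX} D. Chae, Q. Miao and L. Xue, Global regularity of non-diffusive temperature fronts for the 2D viscous Boussinesq system. arXiv preprint (2021).

\bibitem{Che} J.-Y. Chemin, Sur le mouvement des particules d'un fluide parfait incompressible bidimensionnel. Invent. Math., \textbf{103} (1991), 599--629.

\bibitem{CH} J. Chen and T. Y. Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis. arXiv:2210.07191.

\bibitem{DP} R. Danchin and M. Paicu, Global existence results for the anisotropic Boussinesq system in dimension two. Math. Models Methods Appl. Sci., \textbf{21} (2011), 421--457.

\bibitem{DZ} R. Danchin and X. Zhang, Global persistence of geometrical structures for the Boussinesq equation with no diffusion. Comm. Partial Differential Equations, \textbf{42} (2017), 68--99.

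\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces. Invent. Math., \textbf{98} (1989), 511--547.

\bibitem{GG} F. Gancedo and E. Garc\'ia-Ju\'arez, Global regularity for 2D Boussinesq temperature patches with no diffusion. Ann. PDE, \textbf{3} (2017), Art. 14.

\bibitem{GGS} F. Gancedo, R. Granero-Belinch\'on and E. Salguero, Long time interface dynamics for gravity Stokes flow. SIAM J. Math. Anal., \textbf{57} (2025).

\bibitem{HL} T. Y. Hou and C. Li, Global well-posedness of the viscous Boussinesq equations. Discrete Contin. Dyn. Syst., \textbf{12} (2005), 1--12.

\bibitem{KPY} A. Kiselev, J. Park and Y. Yao, Small scale formation for the 2-dimensional Boussinesq equation. Anal. PDE, \textbf{18} (2025).

\bibitem{KY} A. Kiselev and Y. Yao, Small scale formations in the incompressible porous media equation. Arch. Ration. Mech. Anal., \textbf{247} (2023), Paper No. 1.

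\bibitem{LLT} A. Larios, E. Lunasin and E. S. Titi, Global well-posedness for the 2D Boussinesq system with anisotropic viscosity and without heat diffusion. J. Differential Equations, \textbf{255} (2013), 2636--2654.

\bibitem{LT} J. Li and E. S. Titi, Global well-posedness of the 2D Boussinesq equations with vertical dissipation. Arch. Ration. Mech. Anal., \textbf{220} (2016), 983--1001.

\bibitem{LM} P.-L. Lions and N. Masmoudi, Global solutions for some Oldroyd models of non-Newtonian flows. Chinese Ann. Math. Ser. B, \textbf{21} (2000), 131--146.

\bibitem{Y} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid. Zh. Vychisl. Mat. Mat. Fiz., \textbf{3} (1963), 1032--1066.

\bibitem{Z} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing. arXiv:2610.06544.

\end{thebibliography}
\end{document}
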